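\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\fil}{\operatorname{fill}}
\newcommand{\inte}{\operatorname{int}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Uniform convergence to the Wulff shape for the canonical Ising model in three and more dimensions}
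\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the Ising model on a $d$-dimensional torus of side $N$, at any temperature below the critical one, and fix its total magnetization at a value that forces a small macroscopic droplet of the minority phase. For $d\ge3$, the droplet is known to be close to the Wulff shape in $L^1$. This leaves room for long thin protrusions and for further droplets of small volume. We prove that neither occurs. There is a single large contour, it converges to the boundary of the Wulff shape in Hausdorff distance, and all other contours have size $O(\log N)$. At low temperature this holds for the microscopic Peierls contours. The proof weighs the probability gained by erasing a defect against the cost of restoring the magnetization. By reflecting configurations, we show that this cost is $O(1/N)$ per spin.
\end{abstract}

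\tableofcontents

\section{Introduction}
\subsection{Model and main results}
For $d\ge3$ and $N$ a power of two, let $\T_N=(\Z/N\Z)^d$, and let $\P$ be the law of the nearest-neighbour Ising model on $\T_N$:
\[
\P(\sigma)\propto\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y\Big),\qquad \sigma\in\{-1,1\}^{\T_N}.
\]
We assume that $\beta>\beta_c(d)$, so that the spontaneous magnetization $m_*$ is positive. Write $M(A)=\sum_{x\in A}\sigma_x$ and $M=M(\T_N)$. For an even integer $m$, the \emph{canonical measure} is $\P_m=\P(\,\cdot\mid M=m)$. When $0<m<m_*N^d$, the two phases have to coexist under $\P_m$, and we are interested in the geometry of the minus phase.

Let $\tau$ be the surface tension, and let
\[
W=\{y\in\R^d: y\cdot n\le\tau(n)\text{ for all unit vectors }n\}
\]
be the Wulff shape. It is compact and convex, contains the origin in its interior, and is invariant under sign changes of the coordinates. For $0<a<m_*$, let $W_a$ be the dilate of $W$ with volume $(m_*-a)/(2m_*)$. Its surface energy is
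\[
I(a)=\int_{\partial W_a}\tau(n)\,d\mathcal H^{d-1}=\mathrm{const}\cdot(m_*-a)^{(d-1)/d}.
\]
For $z$ in the unit torus $(\R/\Z)^d$, let $\chi_{a,z}$ equal $-1$ on $z+W_a$ and $+1$ elsewhere. Tile $\T_N$ by cubes whose side $L_N$ is the smallest power of two above $(\log N)^2$. Averaging the spins in each cube and rescaling by $1/N$ gives a function $\bar\sigma$ on the unit torus. Put
\[
\Delta_a=\min_z\|\bar\sigma-m_*\chi_{a,z}\|_{L^1}.
\]
The Wulff construction in dimensions $d\ge3$, due to Bodineau \cite{Bod99} and to Cerf and Pisztora \cite{CP}, gives the following.

\begin{thmx}\label{thm:A}
There is $a_0\in(0,m_*)$, with $W_{a_0}\subset[-\frac18,\frac18]^d$, such that for all $a\in(a_0,m_*)$ and $\delta>0$,
\begin{gather}
\lim_{N\to\infty}N^{1-d}\log\P(|M|\le aN^d)=-I(a),\label{eq:A1}\\
\limsup_{N\to\infty}N^{1-d}\log\P(0\le M\le aN^d,\ \Delta_a>\delta)<-I(a).\label{eq:A2}
\end{gather}
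\end{thmx}

\noindent The periodic setting is that of \cite[Part 2]{BIV}. The number $a_0$ is taken large enough that Wulff shapes are the only minimizers of the surface energy on the torus; then \eqref{eq:A2} is the combination of exponential tightness with the large deviation upper bound. The hypothesis on $\beta$ made there holds for every $\beta>\beta_c$ by \cite{Bod05,Bod06}.

Theorem~\ref{thm:A} only sees volumes of order $N^d$. It would remain true if the droplet had protrusions of length comparable to $N$, or if there were further droplets of radius $N^{0.99}$. Such defects change the probability by a factor $e^{-o(N^{d-1})}$, which is below the precision of the theorem. In two dimensions they are ruled out by the theory of Dobrushin, Koteck\'y and Shlosman \cite{DKS,IS98}, which also handles the exact constraint $M=m$. To our knowledge, the corresponding statements have remained open for $d\ge3$, even at low temperature. We prove them here.

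Fix $a\in(a_0,m_*)$ and even integers $m_N$ with $m_N/N^d\to a$. Our first result replaces convergence in $L^1$ by uniform convergence away from the boundary of the droplet.

\begin{thm}\label{thm:uniform}
For all $\eps,\delta\in(0,1/2)$ there is $C$ such that the following holds with $\P_{m_N}$-probability tending to one. There is $z\in(\R/\Z)^d$ such that every cube $Q\subset\T_N$ of side at least $C(\log N)^{1/(d-1)}$ satisfies
\begin{align*}
\big|M(Q)/|Q|+m_*\big|&\le\eps\quad\text{if } Q/N\subset z+(1-\delta)W_a,\\
\big|M(Q)/|Q|-m_*\big|&\le\eps\quad\text{if } (Q/N)\cap(z+(1+\delta)W_a)=\varnothing.
\end{align*}
\end{thm}

The scale $(\log N)^{1/(d-1)}$ is the one at which cubes of the wrong sign already appear in a pure phase.

The second result describes the interface. A \emph{Peierls contour} is a connected component of the union of the closed unit faces dual to the edges $xy$ with $\sigma_x\ne\sigma_y$. Its size is its number of faces. These contours are useful only at low temperature. For general $\beta$ we use \emph{block contours}, the connected components of the set of blocks of a fixed side $K$ that are not in a pure phase. They are defined in Section~\ref{sec:prelim}, and their size is their number of blocks.

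\begin{thm}\label{thm:contour}
Consider either
\begin{enumerate}
\item[(i)] block contours, for any $\beta>\beta_c$ and any sufficiently large $K$; or
\item[(ii)] Peierls contours, for $\beta\ge\beta_0(d)$.
\end{enumerate}
There is $C$ such that for every $\delta>0$, with $\P_{m_N}$-probability tending to one, exactly one contour has size larger than $C\log N$. After rescaling by $1/N$, this contour is within Hausdorff distance $\delta$ of a translate of $\partial W_a$.
\end{thm}

Both theorems rest on the following information about the law of $M$. Write
\[
g(m)=\log\P(M=m).
\]

\begin{thm}\label{thm:ratio}
Let $J\subset(a_0,m_*)$ be a compact interval. Uniformly over even $m$ with $m/N^d\in J$,
\begin{gather}
g(m)=-N^{d-1}\big(I(m/N^d)+o(1)\big),\label{eq:local}\\
\P(M=m+k)\le e^{C|k|/N}\,\P(M=m)\quad\text{for all even }k.\label{eq:ratio}
\end{gather}
In particular, $\P(M=m+2)/\P(M=m)=1+O(1/N)$. Moreover, if $k_N$ is even and $N^{d-1}\ll k_N\ll N^d$, then
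\begin{equation}\label{eq:GT}
\frac{N}{k_N}\big(g(m_N+k_N)-g(m_N)\big)\longrightarrow -I'(a).
\end{equation}
\end{thm}

The increments of $g$ play the role of a chemical potential. Thus \eqref{eq:GT} is a form of the Gibbs--Thomson law: the chemical potential is inversely proportional to the radius of the droplet.

\begin{remark}
We obtain no rate for $\delta$ in Theorems~\ref{thm:uniform} and~\ref{thm:contour}, because Theorem~\ref{thm:A} provides none. Periodic boundary conditions are essential to our proof of \eqref{eq:ratio}. That $N$ is a power of two is used only to quote \cite{BIV} and to tile the torus by blocks.
\end{remark}

\subsection{Related works}
In two dimensions, the Wulff construction in the canonical ensemble was carried out at low temperature in \cite{DKS}, and up to the critical point by Ioffe and Schonmann \cite{IS98}. Biskup, Chayes and Koteck\'y \cite{BCK} proved a Gibbs--Thomson formula in the same dimension. These works use planar skeletons of contours and local limit theorems.

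In higher dimensions, the $L^1$ approach was developed for percolation by Cerf \cite{Cerf00} and for the Ising model in \cite{Bod99,CP}. It relies on Pisztora's coarse graining \cite{Pisztora}. We refer to \cite{BIV,Cerf06} for both theories and the gap between them. The closest earlier result to ours is by Bodineau and Ioffe \cite{BI}. Assuming strict convexity of the surface tension, they proved stability in Hausdorff distance for a coarse-grained interface imposed by boundary conditions. They cut off protrusions along a minimal section, and we use the same device. It is the discrete counterpart of De Giorgi's density estimates; see \cite{Maggi}. The additional difficulty here is the constraint $M=m$, which is violated as soon as a protrusion is removed.

To overcome it we follow the strategy of Ding, Fukushima, Sun and Xu \cite{DFSX}, who studied a random walk among Bernoulli obstacles. There the localizing ball was known to contain a vanishing proportion of obstacles \cite{DX}, and they proved that it contains none. Their proof uses two modifications of the environment. One controls the ratios of tail probabilities of a principal eigenvalue. The other removes defects, in a ball selected from a nested family, and gains more than those ratios can cost. Neither step requires sharp asymptotics for the rare event. In the present paper the magnetization takes the place of the eigenvalue, and Theorem~\ref{thm:ratio} takes the place of their tail estimate.

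The modifications themselves are different. On microscopic scales we resample isolated spins, in the spirit of the pattern arguments used for ratio limit theorems \cite{Madras}. On larger scales we use reflection positivity \cite{FILS}. Reflecting a droplet in a plane that misses its centre produces one larger droplet and one smaller one, and this makes $g$ almost convex.

\subsection{Organization of the paper and notation}
Section~\ref{sec:prelim} sets up the coarse graining. Section~\ref{sec:outline} states the intermediate results and derives from them Theorems~\ref{thm:uniform}, \ref{thm:contour}(i) and~\ref{thm:ratio}. The results on the law of $M$ are proved in Section~\ref{sec:price}. Those on contours, together with Theorem~\ref{thm:contour}(ii), are proved in Section~\ref{sec:clear}. Appendix~\ref{app} contains some lattice geometry.

The constants $C,c>0$ may change from line to line. They may depend on $d,\beta,a,J$ and on the block parameters $\eps,K$, but not on $N$ or $\delta$. We write $C_d$ for constants depending only on $d$. Distances and diameters on lattices are taken in the $\ell^\infty$ norm, and $N$ is always assumed large. ``With high probability'' means with $\P_{m_N}$-probability tending to one.

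\section{Preliminaries}\label{sec:prelim}
We extend $\P$ to the Edwards--Sokal coupling $(\sigma,\omega)$; see \cite{Grimmett}. Let $p=1-e^{-2\beta}$. Given $\sigma$, edges between equal spins are open independently with probability $p$, and all other edges are closed. The marginal law of $\omega$ is the FK measure with cluster weight $2$. Given $\omega$, the clusters receive independent uniform signs.

\medskip\noindent\textbf{(a) Good blocks.}
Fix $\eps\in(0,m_*/10]$ and a power of two $K$. Blocks are indexed by $\B=(\Z/(N/K)\Z)^d$, and we put
\[
B_i=Ki+[0,K)^d,\qquad B_i^+=Ki+[-K,2K)^d.
\]
Two blocks are \emph{adjacent} if their indices are at distance $1$. Connectedness of sets of blocks refers to this relation.

A block $i$ is \emph{regular} if the following three conditions hold.
\begin{itemize}
\item The restriction of $\omega$ to $B_i^+$ has exactly one cluster $\cC_i$ of diameter at least $\sqrt K$.
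\item The restriction of $\omega$ to $B_i$ has a cluster of diameter at least $\sqrt K$.
\item $\big||\cC_i\cap B_i|-m_*K^d\big|\le\eps K^d/2$.
\end{itemize}
It is \emph{good} if it is regular and $|M(B_i\setminus\cC_i)|\le\eps K^d/2$. The \emph{sign} of a good block is the spin of $\cC_i$.

\begin{thmx}[\cite{Pisztora,Bod05,Bod06}]\label{thm:B}
Let $d\ge3$, $\beta>\beta_c$ and $\eps>0$. Under the FK measure on $B_i^+$, the probability that $i$ is regular tends to one as $K\to\infty$, uniformly in the boundary condition.
\end{thmx}

For a set $\Gamma$ of blocks, let $U_\Gamma=\bigcup_{i\in\Gamma}B_i^+$. Let $\omega_\Gamma$ be obtained from $\omega$ by closing every edge that lies inside some $B_i^+$ with $i\in\Gamma$. Let $\widehat U_\Gamma$ be the union of the $\omega_\Gamma$-clusters that meet $U_\Gamma$. It is also the union of the $\omega$-clusters that meet $U_\Gamma$. Finally, let $\cF_\Gamma$ be the $\sigma$-field generated by $\omega_\Gamma$ and the spins outside $\widehat U_\Gamma$. Given $\cF_\Gamma$, the remaining edges follow an FK measure with a boundary condition, and the $\omega$-clusters in $\widehat U_\Gamma$ receive independent uniform signs.

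\begin{lemma}\label{lem:blocks}
Let $q>0$. For $K$ large enough, the following hold.
\begin{enumerate}
\item[(P1)] Adjacent good blocks have the same sign.
\item[(P2)] If $i$ is good, every open path from outside $B_i^+$ to $B_i$ meets $\cC_i$.
\item[(P3)] If $i$ is good with sign $s$, then $|M(B_i)-sm_*K^d|\le\eps K^d$.
\item[(P4)] For every $\Gamma\subset\B$, $\ \P(\text{no block of $\Gamma$ is good}\mid\cF_\Gamma)\le q^{|\Gamma|}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $i$ and $j$ are adjacent then $B_i\subset B_j^+$, so a cluster of diameter at least $\sqrt K$ in $B_i$ lies in both $\cC_i$ and $\cC_j$. This gives (P1). Properties (P2) and (P3) follow directly from the definitions.

For (P4), select $n\ge5^{-d}|\Gamma|$ blocks of $\Gamma$ whose cubes $B_i^+$ are disjoint. Given the edges not inside $B_i^+$, the block $i$ is irregular with probability at most $q_1$, where $q_1\to0$ by Theorem~\ref{thm:B}. If $i$ is regular, then $B_i\setminus\cC_i$ is covered by $\omega$-clusters of diameter less than $\sqrt K$ contained in $B_i^+$. Given $\omega$ and $\cF_\Gamma$, the sums $M(B_i\setminus\cC_i)$ over the selected regular blocks are therefore independent and centred, with variance at most $C_dK^{3d/2}$. Each exceeds $\eps K^d/2$ in absolute value with probability at most $q_2=C_d\eps^{-2}K^{-d/2}$. So the probability in (P4) is at most $(q_1+q_2)^n$.
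\end{proof}

\begin{remark}\label{rem:lowT}
At low temperature we can take $K=1$ and $\eps=m_*/10$. Call $i$ good if all edges of $B_i^+$ are open, and let $\cC_i=B_i^+$. Then (P1) and (P2) are clear. Properties (P3) and (P4) hold for $\beta\ge\beta_0(d,q)$, because $m_*\to1$ and each edge is open with conditional probability at least $p/(2-p)\to1$. In what follows we use only (P1)--(P4), and the fact that goodness of $i$ is determined by the configuration in $B_i^+$.
\end{remark}

\noindent\textbf{(b) Contours.}
The \emph{label} $u_i$ of a block is the sign of $i$ if all blocks within distance $2$ of $i$ are good, and is $0$ otherwise. By (P1), adjacent nonzero labels agree. A \emph{(block) contour} is a connected component of $\{i:u_i=0\}$.

For a set $H$ of blocks, $\partial H$ denotes the set of blocks of $H$ that are adjacent to $H^c$. A set contained in a cube of at most half the side of $\B$ will be regarded as a subset of $\Z^d$. For a finite connected $\gamma\subset\Z^d$, let $\fil(\gamma)$ be the complement of the unbounded component of $\gamma^c$. It has the same diameter as $\gamma$, and $\partial\fil(\gamma)\subset\gamma$. We use the following standard facts.
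\begin{enumerate}
\item[(F1)] If $H\subset\Z^d$ and $H^c$ are both connected, then so is $\partial H$ (see Appendix~\ref{app}).
\item[(F2)] For finite $H$, we have $|H|\le C_d|\partial H|^{d/(d-1)}$ and $|H|\le(\operatorname{diam}H+1)|\partial H|$.
\item[(F3)] At most $C_d^n$ connected sets of $n$ blocks contain a given block.
\item[(F4)] The fills of two distinct contours are disjoint or nested.
\end{enumerate}
Let $\gamma\subset\Z^d$ be a contour and $A$ a component of $\gamma^c$. Then $\partial A$ is connected by (F1), and its labels are nonzero, so they are all equal. When $A$ is unbounded, we call $\partial A$ the \emph{outer layer} of $\gamma$, and its label the \emph{outer label}.

Let $\ell=8\log N$. A contour is \emph{small} if its diameter is at most $\ell$, and \emph{large} otherwise. A small contour is \emph{maximal} if its fill is not contained in the fill of another small contour. Define $\bar u_i$ to be the outer label of $\gamma$ if $i$ lies in the fill of a maximal small contour $\gamma$, and put $\bar u_i=u_i$ otherwise. Thus $\bar u$ is obtained by erasing the small contours. The following is checked in Appendix~\ref{app}.

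\begin{lemma}\label{lem:ubar}
The field $\bar u$ vanishes exactly on the large contours. Its nonzero values on adjacent blocks agree, and $\bar u=u$ on blocks adjacent to a large contour. If $s\in\{\pm1\}$ and $u\neq s$ throughout a connected set of diameter larger than $\ell$, then $\bar u\ne s$ throughout that set.
\end{lemma}

\section{Proof Outline}\label{sec:outline}
Suppose that a defect of volume $v$ is erased. The probability of the configuration increases by a factor of at least $\exp(cv^{(d-1)/d})$, but $M$ changes by an amount of order $v$. By \eqref{eq:ratio}, this change is worth a factor of at most $\exp(Cv/N)$. The gain wins whenever $v\ll N^d$, which is exactly the range that Theorem~\ref{thm:A} leaves open. We now state the two halves of this argument.

\subsection{The Price of Magnetization}
In this subsection, all statements are uniform over even $m$ with $m/N^d$ in a compact interval $J\subset(a_0,m_*)$. The first step is to transfer Theorem~\ref{thm:A} to the exact constraint.

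\begin{lemma}\label{lem:exact}
The asymptotics \eqref{eq:local} hold, and $\P_m(\Delta_{m/N^d}>\delta)\to0$ for every $\delta>0$.
\end{lemma}

The next two lemmas say that $g$ is almost convex. The first is useful for steps up to order $N^{d-1}$, and the second for longer steps.

\begin{lemma}\label{lem:short}
For every even $k$ with $2\le k\le cN^d$,
\[
g(m+k)+g(m-k)-2g(m)\ge-Ck^2/N^d.
\]
\end{lemma}

\begin{lemma}\label{lem:long}
For every $t$ with $8N^{d-1}<t\le cN^d$, there is an even $k\in[t/4,3t/4]$ such that
\[
g(m+k)+g(m-k)-2g(m)\ge-C\log N.
\]
\end{lemma}

The local slopes of a convex function are controlled by its macroscopic ones. The following is a version of this principle that tolerates the errors above.

\begin{proposition}\label{prop:slope}
There is $A>0$ with the following property. For every $\theta>0$ there is $\rho>0$ such that, for large $N$ and all even $k$ with $|k|\le\rho N^d$,
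\begin{equation}\label{eq:slope}
g(m+k)-g(m)\le-I'\Big(\frac m{N^d}\Big)\frac kN+\theta\frac{|k|}N+AN^{d-2}\log\Big(1+\frac{|k|}{N^{d-1}}\Big).
\end{equation}
\end{proposition}

\begin{proof}[\bf Proof of Theorem \ref{thm:ratio}]
Lemma~\ref{lem:exact} gives \eqref{eq:local}. Take $\theta=1$ in \eqref{eq:slope}. Since $\log(1+x)\le x$, we get \eqref{eq:ratio} for $|k|\le\rho N^d$. For larger $|k|$, \eqref{eq:ratio} follows from $g(m+k)\le0$ and $g(m)\ge-CN^{d-1}$.

For $k=k_N$, the last term of \eqref{eq:slope} is $o(k_N/N)$. Applying \eqref{eq:slope} at $m_N$ with step $k_N$, and at $m_N+k_N$ with step $-k_N$, and then letting $\theta\to0$, we obtain \eqref{eq:GT}.
\end{proof}

\subsection{Clearing of Defects}
The following event describes a region $H$ that is surrounded by a single phase, except at a set $\Sigma$ of blocks where it will be cut off.

\begin{defn}\label{def:E}
For $\Gamma,\Sigma\subset\B$ and $v\ge0$, let $\cE(\Gamma,\Sigma,v)$ be the event that all blocks of $\Gamma$ have label $0$, and that there exist a set $H\supset\Gamma$ and a sign $s\in\{\pm1\}$ such that
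\begin{itemize}
\item $|H|\le v$ and $\partial H\subset\Gamma\cup\Sigma$;
\item every block outside $H$ that is adjacent to $H\setminus\Sigma$ has label $s$.
\end{itemize}
\end{defn}

\begin{lemma}\label{lem:surgery}
Let $b\ge1$, and suppose that $q$ in (P4) is small enough in terms of $(d,b)$. Then for all $\Gamma,\Sigma$ and $v$,
\begin{gather}
\P(u=0\text{ on }\Gamma)\le e^{-b|\Gamma|},\label{eq:peierls}\\
\P_{m_N}\big(\cE(\Gamma,\Sigma,v)\big)\le4N^d\exp\big(-b|\Gamma|+C(|\Sigma|+v/N)\big).\label{eq:surgery}
\end{gather}
\end{lemma}

From now on $b$ is a large constant depending on $(d,\eps)$, and $K$ is chosen accordingly. In the setting of Remark~\ref{rem:lowT}, it is $\beta_0$ that is chosen accordingly. A union bound gives the following.

\begin{cor}\label{cor:min}
There is $C_1$ such that the following holds with high probability. Whenever $\Gamma\cup\Sigma$ has at most two connected components and $\cE(\Gamma,\Sigma,v)$ occurs for an integer $v\le N^d$,
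\begin{equation}\label{eq:min}
|\Gamma|\le C_1(|\Sigma|+v/N)+\log N.
\end{equation}
In particular, every small contour has at most $\ell$ blocks.
\end{cor}

Applied in a family of nested cubes, \eqref{eq:min} shows that a large contour cannot be a thin protrusion into either phase.

\begin{lemma}\label{lem:density}
There are $c_1,c_2>0$ such that the following holds with high probability. For every block $x$ of a large contour, every $s\in\{\pm1\}$ and every integer $r\in[2\ell,c_1N]$,
\[
|\{i\in\B:|i-x|\le r,\ \bar u_i\ne s\}|\ge c_2r^d.
\]
\end{lemma}

The last ingredient relates $\bar u$ to the spins.

\begin{lemma}\label{lem:average}
With high probability, the following hold.
\begin{enumerate}
\item[(a)] The large contours contain at most $CN^{d-1}$ blocks in total.
\item[(b)] Let $Q$ be a cube made of blocks, of side at least $C(\log N)^{1/(d-1)}$, that contains no block of a large contour. If $s$ is the value of $\bar u$ on $Q$, then $|M(Q)/|Q|-sm_*|\le5\eps$.
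\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof of Theorems \ref{thm:uniform} and \ref{thm:contour}(i)]
It suffices to treat small $\delta$. We work on the events of Corollary~\ref{cor:min} and Lemmas~\ref{lem:density} and~\ref{lem:average}. By Lemma~\ref{lem:exact}, we may also assume that $\|\bar\sigma-m_*\chi_{a,z}\|_{L^1}\le\delta_N$ for some $z$, where $\delta_N\to0$. We identify a block $i$ with the point $Ki/N$, and we may take $z$ to be such a point.

Divide the blocks into three sets:
\begin{itemize}
\item the \emph{core}, consisting of those in $z+(1-\delta)W_a$;
\item the \emph{outside}, consisting of those not in $z+(1+\delta)W_a$;
\item the \emph{shell}, consisting of the remaining ones.
\end{itemize}
The shell has at most $C\delta N^d$ blocks. Since $W$ is convex and invariant under sign changes, decreasing the absolute value of a coordinate does not lead out of $W$. Hence the core and the outside are connected, even by nearest-neighbour steps.

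\smallskip\noindent\emph{Step 1: $\bar u$ is close to $\chi_{a,z}$.}
By Lemma~\ref{lem:average}(a), the cubes of side $L_N$ that meet a large contour cover a fraction at most $CL_N^d/N=o(1)$ of the torus. On every other such cube, Lemma~\ref{lem:average}(b) gives $|\bar\sigma-m_*\bar u|\le5\eps\le m_*/2$. There, $\bar u\neq\chi_{a,z}$ implies $|\bar\sigma-m_*\chi_{a,z}|\ge m_*$. So $\bar u=\chi_{a,z}$ on all but $o(N^d)$ blocks.

\smallskip\noindent\emph{Step 2: all large contours lie in the shell.}
Suppose that a block $x$ of a large contour lies in the core or in the outside. Then $\chi_{a,z}$ equals a constant $s$ within distance $r=\lfloor c\delta N\rfloor$ of $x$. By Lemma~\ref{lem:density}, $\bar u\ne s$ on at least $c_2r^d$ of these blocks. This contradicts Step 1.

By Lemma~\ref{lem:ubar}, $\bar u$ is therefore constant on the core and on the outside. By Step 1 its values there are $-1$ and $+1$, respectively. Theorem~\ref{thm:uniform} now follows from Lemma~\ref{lem:average}(b), used with a smaller $\eps$. Indeed, a cube of side tending to infinity differs from the union of the blocks it contains by a vanishing fraction of its volume.

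\smallskip\noindent\emph{Step 3: every large contour surrounds the core.}
Let $\gamma$ be a large contour and $H=\fil(\gamma)$. The set $H$ misses the outside, and it either contains the core or misses it. In the second case $|H|\le C\delta N^d$, so (F2) gives
\[
|H|\le C_d|H|^{1/d}|\gamma|\le C\delta^{1/d}N|\gamma|.
\]
The event $\cE(\gamma,\varnothing,|H|)$ occurs, so \eqref{eq:min} gives $|\gamma|\le2\log N$ if $\delta$ is small. This is impossible for a large contour. Hence $H$ contains the core, and $|\gamma|\ge cN^{d-1}$ by (F2).

\smallskip\noindent\emph{Step 4: there is exactly one large contour.}
There is at least one, because $\bar u$ is not constant. Suppose that there are more. Their fills are nested by Step 3 and (F4). Let $\gamma_1$ be the outermost large contour and $\gamma_2$ the next one. Let $A_j$ be the component of $\gamma_j^c$ that contains the core. Write $s_0$ for the outer label of $\gamma_1$, and $s_j$ for the label on $\partial A_j$.

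The set $A_1\setminus\fil(\gamma_2)$ is connected, since a path in $A_1$ can be diverted along the outer layer of $\gamma_2$. It meets no large contour, and it contains both $\partial A_1$ and that layer. By Lemma~\ref{lem:ubar}, the outer label of $\gamma_2$ is therefore $s_1$.

Two of the signs $s_0,s_1,s_2$ coincide. Define
\[
(\Gamma,H)=\begin{cases}
(\gamma_1,\ \fil(\gamma_1)\setminus A_1)&\text{if }s_0=s_1,\\
(\gamma_2,\ \fil(\gamma_2)\setminus A_2)&\text{if }s_0\ne s_1=s_2,\\
(\gamma_1\cup\gamma_2,\ \fil(\gamma_1)\setminus A_2)&\text{if }s_0=s_2\neq s_1.
\end{cases}
\]
In each case $H$ lies in the shell and $\cE(\Gamma,\varnothing,|H|)$ occurs. So \eqref{eq:min} gives $cN^{d-1}\le C\delta N^{d-1}+\log N$, which fails for small $\delta$.

\smallskip
Let $\gamma_*$ be the unique large contour. All other contours have at most $\ell$ blocks, by Corollary~\ref{cor:min}. Since $\gamma_*$ lies in the shell, it is within distance $C\delta$ of $z+\partial W_a$. Conversely, within distance $C\delta$ of any point of $z+\partial W_a$ there is a path from the core to the outside, and this path must meet $\gamma_*$.
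\end{proof}

\section{The Price of Magnetization}\label{sec:price}
\subsection{Proof of Lemma \ref{lem:exact}}
We can lower the magnetization by an exact amount by flipping a compact set of spins.

\begin{claim}\label{claim:flip}
Let $m\ge a_0N^d$ and $2\le k\le a_0N^d$ be even, and let $\mathcal A\subset\{M=m\}$ be a set of spin configurations. Let $\mathcal A'$ consist of the configurations with $M=m-k$ that differ from an element of $\mathcal A$ in at most $Ck$ sites. Then
\[
\P(\mathcal A)\le N^{2d}\exp\big(Ck^{(d-1)/d}\big)\,\P(\mathcal A').
\]
\end{claim}
\begin{proof}
Let $r=\lceil(k/2a_0)^{1/d}\rceil\le N$ and $\sigma\in\mathcal A$. Averaging over translates, we find a cube $Q$ of side $r$ with $M(Q)\ge a_0r^d\ge k/2$. Order its sites lexicographically. The partial sums of the spins move by unit steps, so some initial segment $S$ has $M(S)=k/2$. Flipping $S$ produces an element of $\mathcal A'$.

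Every line parallel to an axis meets $S$ in an interval, so at most $2dr^{d-1}$ edges leave $S$. Hence the flip changes the probability by a factor of at most $\exp(4\beta dr^{d-1})$. There are at most $N^{2d}$ possible sets $S$, which bounds the multiplicity of the map.
\end{proof}

By compactness of $J$, it suffices to consider a sequence $m_N$ with $m_N/N^d\to a\in J$. Let $a'>a$ be close to $a$. Then \eqref{eq:A1} gives $g(m_N)\le-(I(a')+o(1))N^{d-1}$.

Since $I$ is strictly decreasing, \eqref{eq:A1} also gives $\P(|M|\le m_N)=o(\P(|M|\le a'N^d))$. By spin-flip symmetry, there is thus an even $m'\in(m_N,a'N^d]$ with $g(m')\ge-(I(a')+o(1))N^{d-1}$. Claim~\ref{claim:flip} yields
\[
g(m_N)\ge g(m')-C(a'-a+o(1))^{(d-1)/d}N^{d-1}-2d\log N.
\]
Letting $a'\downarrow a$ proves \eqref{eq:local}.

Next, choose an even $k$ with $2\le k=o(N^d)$ and $m_N-k\le aN^d$. Changing $Ck$ spins changes $\Delta_a$ by $o(1)$. So Claim~\ref{claim:flip} gives
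\[
\P(M=m_N,\ \Delta_a>\delta)\le e^{o(N^{d-1})}\,\P(0\le M\le aN^d,\ \Delta_a>\delta/2).
\]
By \eqref{eq:A2} and \eqref{eq:local}, the right side is $o(\P(M=m_N))$. Finally, $|\Delta_{m_N/N^d}-\Delta_a|\to0$ uniformly in $\sigma$. \qed

\subsection{Proof of Lemma \ref{lem:short}}
Let $n$ be the number of isolated vertices of $\omega$, and let $S$ be the sum of their spins. Condition on $\omega$ and on all other spins. Then $S$ is a sum of $n$ independent uniform signs; denote its mass function by $b_n$. The variable $y=m-(M-S)$ is determined by the conditioning, and
\[
\P(M=m+k)=\E\,b_n(y+k).
\]

Let $\mathcal T=\{n\ge c'N^d,\ |y|\le n/4\}$. Vertices of even parity have disjoint sets of incident edges. Each of them is isolated with probability at least $(1-p)^{2d}$, given all other edges. So for small $c'$ we have $\P(n<c'N^d)\le e^{-cN^d}$. On $\{M=m\}$ we have $y=S$, and Hoeffding's inequality gives $\P(M=m,\mathcal T^c)\le e^{-cN^d}$. Together with \eqref{eq:local}, this shows that
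\begin{equation}\label{eq:typical}
\P(M=m,\ \mathcal T)\ge(1-e^{-cN^d})\,\P(M=m).
\end{equation}

For $j\in[n/4,3n/4]$,
\[
\binom n{j+1}\binom n{j-1}\Big/\binom nj^2=\frac{j(n-j)}{(j+1)(n-j+1)}\ge e^{-8/n}.
\]
A second difference with step $k/2$ is a sum of $k^2/4$ second differences with unit step. Hence, on $\mathcal T$ and for $k\le c'N^d/4$,
\[
b_n(y+k)\,b_n(y-k)\ge e^{-2k^2/n}\,b_n(y)^2.
\]
By the Cauchy--Schwarz inequality,
\begin{align*}
\P(M=m+k)\,\P(M=m-k)&\ge\Big(\E\big[\sqrt{b_n(y+k)b_n(y-k)}\,;\mathcal T\big]\Big)^2\\
&\ge e^{-Ck^2/N^d}\,\P(M=m,\mathcal T)^2.
\end{align*}
Now apply \eqref{eq:typical}. Since $k\ge2$, its error term is absorbed by increasing $C$. \qed

\subsection{Proof of Lemma \ref{lem:long}}
For $j\in\Z/N\Z$, the planes $\{x_1=j\}$ and $\{x_1=j+N/2\}$ divide the rest of the torus into two halves,
\[
\mathsf L_j=\{j<x_1<j+N/2\},\qquad \mathsf R_j=\{j+N/2<x_1<j+N\}.
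\]
Let $D_j=M(\mathsf L_j)-M(\mathsf R_j)$. This is an even integer, and
\begin{equation}\label{eq:D}
D_{j+N/2}=-D_j,\qquad |D_{j+1}-D_j|\le4N^{d-1}.
\end{equation}

Write $a=m/N^d$. Any translate of $W_a$ fits inside one of the rescaled halves $\mathsf R_j$. So if $\Delta_a$ is small, then for some $j$ the ratio $D_j/N^d$ is close to $2m_*|W_a|=m_*-a$. By Lemma~\ref{lem:exact}, we therefore have $\max_jD_j\ge cN^d$ with $\P_m$-probability at least $1/2$. On this event, \eqref{eq:D} provides $j$ with
\[
|D_j-t/2|\le2N^{d-1}\le t/4.
\]
By the pigeonhole principle and translation invariance, there is an even $k\in[t/4,3t/4]$ such that
\begin{equation}\label{eq:pigeon}
\P(M=m,\ D_0=k)\ge\frac{\P(M=m)}{2N^{d+1}}.
\end{equation}

Let $\Pi$ be the union of the planes $\{x_1=0\}$ and $\{x_1=N/2\}$, and condition on the spins in $\Pi$. The configurations in $\mathsf L_0$ and $\mathsf R_0$ are then independent. Their laws are exchanged by the reflection $x_1\mapsto-x_1$, which fixes $\Pi$ pointwise. Let $f$ be the common conditional mass function of $M(\mathsf L_0)$ and $M(\mathsf R_0)$, and put $y_\pm=(m\pm k-M(\Pi))/2$. Then
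\[
\P(M=m,\ D_0=k)=\E[f(y_+)f(y_-)]
\]
and
\[
\E[f(y_\pm)^2]=\P\big(M(\mathsf L_0)=M(\mathsf R_0)=y_\pm\big)\le\P(M=m\pm k).
\]
By the Cauchy--Schwarz inequality,
\[
\P(M=m,\ D_0=k)^2\le\P(M=m+k)\,\P(M=m-k).
\]
Combined with \eqref{eq:pigeon}, this proves the lemma. \qed

\subsection{Proof of Proposition \ref{prop:slope}}
We use a maximum principle. The three preceding lemmas are applied on a fixed compact interval $J'\subset(a_0,m_*)$ that contains $J$ in its interior. Write $a=m/N^d$ and $h=N^{d-1}$, and let
\[
\varphi(t)=AN^{d-2}\log(1+t/h).
\]
For $0\le k\le t$,
\begin{equation}\label{eq:concave}
2\varphi(t)-\varphi(t+k)-\varphi(t-k)=-AN^{d-2}\log\Big(1-\frac{k^2}{(h+t)^2}\Big)\ge\frac{AN^{d-2}k^2}{(h+t)^2}.
\end{equation}
Fix $s\in\{\pm1\}$ and $T=\rho N^d$. For even $t\in[0,T]$, define
\[
w(t)=g(m+st)-g(m)+sI'(a)\frac tN-\theta\frac tN-\varphi(t).
\]
We have to show that $w\le0$.

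Clearly $w(0)=0$. For $t\in[T/2,T]$, \eqref{eq:local} and Taylor's formula give
\[
g(m+st)-g(m)\le-sI'(a)\frac tN+C\rho\frac tN+o(N^{d-1}).
\]
So $w\le0$ on $[T/2,T]$ if $\rho$ is small and $N$ is large.

Suppose that $w$ has a positive maximum, necessarily at some $t\in(0,T/2)$. For every even $k\le t$, both $t-k$ and $t+k$ lie in $[0,T]$, and hence
\begin{equation}\label{eq:max}
w(t+k)+w(t-k)-2w(t)\le0.
\end{equation}
If $t\le8h$, take $k=t$. By Lemma~\ref{lem:short} and \eqref{eq:concave}, the left side of \eqref{eq:max} is at least $(A/81-C)t^2/N^d$. This is positive for a large $A$ that does not depend on $\theta$.

If $t>8h$, take the $k$ given by Lemma~\ref{lem:long} at the point $m+st$. Then $k/(h+t)\ge2/9$, so the left side of \eqref{eq:max} is at least $4AN^{d-2}/81-C\log N$. This is positive because $d\ge3$. Both cases contradict \eqref{eq:max}. \qed

\section{Clearing of Defects}\label{sec:clear}
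\subsection{Proof of Lemma \ref{lem:surgery}}
Every block with label $0$ is within distance $2$ of a block that is not good. So if $u=0$ on $\Gamma$, then the $2$-neighbourhood of $\Gamma$ contains a set of at least $5^{-d}|\Gamma|$ blocks that are not good. There are at most $2^{5^d|\Gamma|}$ such sets, and (P4) gives \eqref{eq:peierls}.

For \eqref{eq:surgery} we will resample the configuration near these blocks. The following claim controls the effect on $M$. For $G\subset\B$, $s\in\{\pm1\}$ and $n,w\ge0$, let $\mathcal S(G,s,n,w)$ be the event that all but at most $w$ vertices of $\widehat U_G$ are covered by at most $n$ clusters of $\omega_G$ that meet $U_G$ and have spin $s$.

\begin{claim}\label{claim:resample}
For every $m$,
\[
\P\big(\text{no block of $G$ is good},\ \mathcal S(G,s,n,w),\ M=m\big)\le q^{|G|}\,2^n\,\P(|M-m|\le4w).
\]
\end{claim}
\begin{proof}
Let $Y=M(\widehat U_G^{\,c})+s|\widehat U_G|$, which is $\cF_G$-measurable. Let $\mathcal G\in\cF_G$ be the event that $|Y-m|\le2w$ and that all but at most $w$ vertices of $\widehat U_G$ are covered by at most $n$ clusters of $\omega_G$ that meet $U_G$. No condition is imposed on their spins. Since $\mathcal S(G,s,n,w)\cap\{M=m\}\subset\mathcal G$, (P4) bounds the left side by $q^{|G|}\P(\mathcal G)$.

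On $\mathcal G$, select such clusters in an $\cF_G$-measurable way. They lie in at most $n$ clusters of $\omega$. So, given $\cF_G$, they all have spin $s$ with probability at least $2^{-n}$. In that case $|M-Y|\le2w$, and hence $|M-m|\le4w$. Thus $\P(\mathcal G)\le2^n\P(|M-m|\le4w)$.
\end{proof}

Let $F$ be the set of edges with an endpoint in $\bigcup_{i\in\Sigma}B_i$, so that $|F|\le2dK^d|\Sigma|$. Let $\omega^F$ be obtained from $\omega$ by closing $F$. Given $\sigma$, the edges are independent, and each is closed with probability at least $1-p$. Hence, for every event $\mathcal A$,
\begin{equation}\label{eq:cut}
\P\big((\sigma,\omega^F)\in\mathcal A\big)\le(1-p)^{-|F|}\,\P(\mathcal A).
\end{equation}
Note that closing edges does not change $M$.

Suppose that $(\sigma,\omega)\in\cE(\Gamma,\Sigma,v)$, with $H$ and $s$ as in Definition~\ref{def:E}. Let $\mathcal L$ be the set of blocks outside $H$ that are adjacent to $H\setminus\Sigma$. They have label $s$. Each is adjacent to a block of $\partial H\setminus\Sigma\subset\Gamma$, so $|\mathcal L|\le3^d|\Gamma|$.

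For each $i\in\Gamma$ at distance more than $4$ from $\Sigma$, select a block within distance $2$ of $i$ that is not good. Let $G$ be the set of selected blocks. Then
\begin{equation}\label{eq:G}
|G|\ge5^{-d}(|\Gamma|-9^d|\Sigma|).
\end{equation}
The $2$-neighbourhood of a block of $G$ is connected, has label $0$, misses $\Sigma$ and meets $H$. It cannot contain a block of $\mathcal L$, so it is contained in $H\setminus\Sigma$. This has three consequences.
\begin{itemize}
\item The set $U_G$ lies in the blocks of $H$.
\item No edge of $F$ lies inside $U_G$. So the blocks of $G$ are still not good in $(\sigma,\omega^F)$.
\item For $j\in\mathcal L$, the cube $B_j^+$ is disjoint from $U_G$.
\end{itemize}

We now check that
\begin{equation}\label{eq:inS}
(\sigma,\omega^F)\in\mathcal S\big(G,\ s,\ 3^d|\Gamma|+|F|,\ K^dv\big).
\end{equation}
Let $X=\bigcup_{j\in\mathcal L}\cC_j$, where the clusters $\cC_j$ refer to the original $\omega$. All spins in $X$ equal $s$. The set $X$ meets at most $|\mathcal L|$ clusters of $\omega_G$, because no edge of any $\cC_j$ lies inside $U_G$. Closing an edge creates at most one new cluster. So $X$ meets at most $|\mathcal L|+|F|$ clusters of $(\omega^F)_G$, and all of these have spin $s$.

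Consider a cluster of $(\omega^F)_G$ that meets $U_G$ and is not contained in the blocks of $H$. Follow an open path in it from $U_G$ until it first leaves the blocks of $H$. Since $F$ is closed, the path cannot leave from a block of $\Sigma$, so it enters $B_j$ for some $j\in\mathcal L$. It starts outside $B_j^+$ and is open in $\omega$, so it meets $\cC_j$ by (P2). Thus every cluster of $(\omega^F)_G$ that meets $U_G$ either meets $X$ or lies in the blocks of $H$. These blocks contain at most $K^dv$ vertices, and \eqref{eq:inS} follows.

We sum over $s$ and over the at most $2^{5^d|\Gamma|}$ possible sets $G$. By \eqref{eq:cut}, \eqref{eq:G}, \eqref{eq:inS} and Claim~\ref{claim:resample},
\[
\P\big(\cE(\Gamma,\Sigma,v),\,M=m_N\big)\le2\Big(2^{5^d+3^d}q^{5^{-d}}\Big)^{|\Gamma|}e^{C|\Sigma|}\,\P\big(|M-m_N|\le4K^dv\big).
\]
By \eqref{eq:ratio}, the last probability is at most $2N^de^{Cv/N}\P(M=m_N)$. Taking $q$ small proves \eqref{eq:surgery}. \qed

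\subsection{Proofs of Corollary \ref{cor:min} and Lemma \ref{lem:density}}
\begin{proof}[\bf Proof of Corollary \ref{cor:min}]
Suppose that $(\Gamma,\Sigma,v)$ violates \eqref{eq:min}. If $C_1$ is large enough, then the exponent in \eqref{eq:surgery} is at most
\[
-\tfrac b2(|\Gamma|+|\Sigma|)-\tfrac b4\log N.
\]
By (F3), there are at most $N^{2d}C_d^n$ pairs $(\Gamma,\Sigma)$ whose union has $n$ blocks and at most two components. Summing over $n$ and $v$, we find that a violation has probability at most $CN^{4d-b/4}$ when $b$ is large.

For a small contour $\gamma$, the event $\cE(\gamma,\varnothing,|\fil(\gamma)|)$ occurs and $|\fil(\gamma)|\le(\ell+1)^d$. So \eqref{eq:min} gives $|\gamma|\le2\log N\le\ell$.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem:density}]
We work on the event of Corollary~\ref{cor:min}. Let $\Lambda_r$ be the set of blocks within distance $r$ of $x$, and let $S_r=\Lambda_r\setminus\Lambda_{r-1}$. Let $D_r$ be the component of $x$ in $\{i\in\Lambda_r:u_i\ne s\}$. Put
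\[
H_r=\fil(D_r)\subset\Lambda_r,\qquad \Sigma_r=D_r\cap S_r,\qquad \Gamma_r=\partial H_r\setminus S_r.
\]
Then $\Gamma_r\cup\Sigma_r=\partial H_r$, which is connected by (F1).

A block outside $H_r$ that is adjacent to $H_r\setminus\Sigma_r$ lies in $\Lambda_r\setminus D_r$ and is adjacent to $D_r$. So it has label $s$. Each block of $\Gamma_r$ is adjacent to such a block and does not itself have label $s$, so it has label $0$. Thus $\cE(\Gamma_r,\Sigma_r,|H_r|)$ occurs, and \eqref{eq:min} gives
\begin{equation}\label{eq:dens}
|\partial H_r|\le(C_1+1)|\Sigma_r|+C_1|H_r|/N+\log N.
\end{equation}

Let $\ell<r\le c_1N$. Since $x$ belongs to a large contour, $D_r$ has diameter at least $\ell/2$. The connected set $\partial H_r$ has the same diameter, so $\log N\le|\partial H_r|/4$. By (F2) we have $|H_r|\le(2r+1)|\partial H_r|$, so $C_1|H_r|/N\le|\partial H_r|/4$ if $c_1$ is small. Now \eqref{eq:dens} and (F2) yield
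\begin{equation}\label{eq:section}
|\Sigma_r|\ge c|\partial H_r|\ge c|H_r|^{(d-1)/d}.
\end{equation}
Since $H_{r-1}\subset H_r\setminus\Sigma_r$,
\[
|H_r|^{1/d}-|H_{r-1}|^{1/d}\ge\frac{|H_r|-|H_{r-1}|}{d\,|H_r|^{(d-1)/d}}\ge c.
\]
Hence $|H_r|\ge c(r-\ell)^d$, and \eqref{eq:section} gives $|\Sigma_r|\ge c(r-\ell)^{d-1}$.

In particular $D_r$ reaches $S_r$, so its diameter exceeds $\ell$. By Lemma~\ref{lem:ubar}, $\bar u\neq s$ on $\Sigma_r$. The sets $\Sigma_r$ are disjoint, and summing their sizes proves the lemma.
\end{proof}

\subsection{Proof of Lemma \ref{lem:average}}
(a) Let $R$ be the total number of blocks in large contours. Summing \eqref{eq:peierls} over the possible families of large contours and using (F3), we get
\[
\E\,e^{R}\le\exp\Big(N^d\sum_{n>\ell}C_d^ne^{-(b-1)n}\Big)\le2.
\]
Since $\P(M=m_N)\ge e^{-CN^{d-1}}$, Markov's inequality proves (a).

\smallskip
(b) Fix a sign $s$ and a cube $Q$ made of $n_Q$ blocks. Let $\mathcal P$ be the family of connected sets of at most $\ell$ blocks that meet $Q$. Call $\gamma\in\mathcal P$ \emph{present} if it is a maximal small contour with outer label $s$. Let $V$ be the sum of $|\fil(\gamma)|$ over all present $\gamma$. By (F2), we can choose $t=c(\log N)^{-1/(d-1)}$ so that $t|\fil(\gamma)|\le|\gamma|$ for all $\gamma\in\mathcal P$.

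If distinct $\gamma_1,\dots,\gamma_k$ are present, then they are disjoint, and the event
\[
\cE\Big(\bigcup_j\gamma_j,\ \varnothing,\ \sum_j|\fil(\gamma_j)|\Big)
\]
occurs. By \eqref{eq:surgery}, this has $\P_{m_N}$-probability at most $4N^d\prod_je^{-(b-1)|\gamma_j|}$. We expand
\[
e^{tV}=\prod_{\gamma\in\mathcal P}\Big(1+(e^{t|\fil(\gamma)|}-1)\mathbf 1_{\{\gamma\text{ present}\}}\Big)
\]
and use $e^x-1\le xe^x$. Writing $\E_{m_N}$ for expectation under $\P_{m_N}$, we obtain
\[
\E_{m_N}e^{tV}\le4N^d\exp\Big(t\sum_{\gamma\in\mathcal P}|\fil(\gamma)|\,e^{-(b-2)|\gamma|}\Big)\le4N^de^{\eps tn_Q}.
\]
The last step holds by (F2) and (F3), for $b$ large in terms of $(d,\eps)$. Hence
\[
\P_{m_N}(V\ge2\eps n_Q)\le4N^de^{-\eps tn_Q}.
\]
This is at most $N^{-2d}$ once $n_Q\ge C(\log N)^{d/(d-1)}$. So with high probability, $V<2\eps n_Q$ for all such cubes and both signs. We may also assume, by Corollary~\ref{cor:min}, that all small contours have at most $\ell$ blocks.

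Now let $Q$ and $s$ be as in the statement. The cube $Q$ is too large to be contained in the fill of a small contour. So every maximal small contour whose fill meets $Q$ must itself meet $Q$. Its outer label is $s$, and it is therefore present. It follows that all but at most $2\eps n_Q$ blocks of $Q$ have $u=\bar u=s$. By (P3), $|M(Q)/|Q|-sm_*|\le\eps+4\eps$. \qed

\subsection{Proof of Theorem \ref{thm:contour}(ii)}
We use the blocks of side $K=1$ from Remark~\ref{rem:lowT}, and work on the event from the proof of Theorem~\ref{thm:contour}(i). The endpoints of the edges dual to a Peierls contour $\lambda$ have label $0$ and form a connected set. So they lie in a single block contour. Call $\lambda$ \emph{long} if its size $|\lambda|$ exceeds $2d\ell$. For a long contour, these endpoints lie in $\gamma_*$, and hence in the shell.

In all cases $\lambda$ fits in a cube of side $N/2$. It is then the boundary of a unique set of sites $\inte\lambda$ in that cube. Let $\lambda,\lambda'$ be disjoint candidates of this kind, where $\lambda'$ may be empty, and let $v=|\inte\lambda\,\triangle\inte\lambda'|$. Flipping the spins in $\inte\lambda\,\triangle\inte\lambda'$ erases both contours, leaves the others unchanged, and changes $M$ by at most $2v$. By \eqref{eq:ratio},
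\[
\P_{m_N}(\lambda,\lambda'\text{ are Peierls contours})\le2N^d\exp\big(-2\beta(|\lambda|+|\lambda'|)+Cv/N\big).
\]
There are at most $N^{2d}C_d^n$ pairs of total size $n$. For large $\beta$, the union bound in the proof of Corollary~\ref{cor:min} shows that with high probability every such pair of Peierls contours satisfies
\begin{equation}\label{eq:pair}
|\lambda|+|\lambda'|\le Cv/N+\log N.
\end{equation}

The interior of a long contour $\lambda$ misses the outside, and it either contains the core or misses it. In the second case $|\inte\lambda|\le C\delta^{1/d}N|\lambda|$ by the isoperimetric inequality, which contradicts \eqref{eq:pair} with $\lambda'$ empty. So $\inte\lambda$ contains the core, and $|\lambda|\ge cN^{d-1}$. For two long contours we would have $v\le C\delta N^d$, which again contradicts \eqref{eq:pair}. Hence there is at most one.

It remains to show that there is one. Let $A$ be the component of $\gamma_*^c$ that contains the core. The set $\partial A$ and the outer layer of $\gamma_*$ are connected and have diameter at least $cN$. By Lemma~\ref{lem:ubar}, their labels are $-1$ and $+1$. The spin is constant in the neighbourhood of a site with nonzero label, so each of these two sets lies entirely on one side of every Peierls contour. A lattice path from one set to the other crosses an odd number of faces. Hence some Peierls contour has exactly one of the two sets in its interior, and this contour is long.

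The unique long contour lies within distance $1$ of the shell and separates the core from the outside. The bound on the Hausdorff distance follows as in part (i). \qed

\appendix
\section{Lattice geometry}\label{app}
\begin{proof}[\bf Proof of (F1)]
The argument is that of Tim\'ar \cite{Timar}. In the graph on $\Z^d$ with $\ell^\infty$ adjacency, every cycle is a sum of triangles modulo $2$. Indeed, modulo triangles each edge can be replaced by a nearest-neighbour path, and each unit square is a sum of two triangles.

Suppose that $\partial H$ splits into nonempty sets $X$ and $Y$ that are not adjacent. Mark the edges between $X$ and $H^c$. A triangle contains zero or two edges between $H$ and $H^c$. If it contains two, their endpoints in $H$ are equal or adjacent, so both edges are marked or neither is. Hence every cycle contains an even number of marked edges.

On the other hand, since $H$ and $H^c$ are connected, there is a cycle that leaves $H$ once, from $X$, and re-enters it once, at $Y$. This cycle has exactly one marked edge, a contradiction.
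\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem:ubar}]
A large contour cannot meet the fill of a small one. Otherwise it would be contained in that fill, whose diameter is at most $\ell$. This proves the first assertion.

Let $\gamma$ be a large contour or a maximal small one, and let $j\notin\gamma$ be adjacent to $\gamma$, so that $u_j\ne0$. If $j$ were in the fill of a small contour $\gamma'\ne\gamma$, then $\gamma$ would lie in the same bounded component of $(\gamma')^c$ as $j$. This is impossible in both cases. Hence $\bar u=u$ on blocks adjacent to a large contour, and also on the outer layer of a maximal small contour.

Now consider two adjacent blocks with nonzero $\bar u$. If one of them lies in the fill of a maximal small contour, then the other lies in the same fill or in its outer layer, and the two values of $\bar u$ agree. Otherwise $\bar u=u$ at both blocks, and the values agree by (P1).

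Finally, suppose that $u_i\ne s$ and $\bar u_i=s$. Then $i$ lies in the fill of a small contour with outer label $s$. A connected set that contains $i$ and avoids the label $s$ cannot leave this fill, so its diameter is at most $\ell$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCK} M. Biskup, L. Chayes and R. Koteck\'y. A proof of the Gibbs--Thomson formula in the droplet formation regime. \emph{J. Stat. Phys.} 116, 2004.
\bibitem{Bod99} T. Bodineau. The Wulff construction in three and more dimensions. \emph{Comm. Math. Phys.} 207, 1999.
\bibitem{Bod05} T. Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132, 2005.
\bibitem{Bod06} T. Bodineau. Translation invariant Gibbs states for the Ising model. \emph{Probab. Theory Related Fields} 135, 2006.
\bibitem{BI} T. Bodineau and D. Ioffe. Stability of interfaces and stochastic dynamics in the regime of partial wetting. \emph{Ann. Henri Poincar\'e} 5, 2004.
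\bibitem{BIV} T. Bodineau, D. Ioffe and Y. Velenik. Rigorous probabilistic analysis of equilibrium crystal shapes. \emph{J. Math. Phys.} 41, 2000.
\bibitem{Cerf00} R. Cerf. Large deviations for three dimensional supercritical percolation. \emph{Ast\'erisque} 267, 2000.
\bibitem{Cerf06} R. Cerf. \emph{The Wulff Crystal in Ising and Percolation Models}. Lecture Notes in Math. 1878, Springer, 2006.
\bibitem{CP} R. Cerf and \'A. Pisztora. On the Wulff crystal in the Ising model. \emph{Ann. Probab.} 28, 2000.
\bibitem{DFSX} J. Ding, R. Fukushima, R. Sun and C. Xu. Distribution of the random walk conditioned on survival among quenched Bernoulli obstacles. arXiv:1910.04449.
\bibitem{DX} J. Ding and C. Xu. Localization for random walks among random obstacles in a single Euclidean ball. arXiv:1807.08168.
\bibitem{DKS} R. Dobrushin, R. Koteck\'y and S. Shlosman. \emph{Wulff Construction: A Global Shape from Local Interaction}. Amer. Math. Soc., 1992.
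\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon. Phase transitions and reflection positivity. I. \emph{Comm. Math. Phys.} 62, 1978.
\bibitem{Grimmett} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{IS98} D. Ioffe and R. H. Schonmann. Dobrushin--Koteck\'y--Shlosman theorem up to the critical temperature. \emph{Comm. Math. Phys.} 199, 1998.
\bibitem{Madras} N. Madras. A pattern theorem for lattice clusters. \emph{Ann. Comb.} 3, 1999.
\bibitem{Maggi} F. Maggi. \emph{Sets of Finite Perimeter and Geometric Variational Problems}. Cambridge Univ. Press, 2012.
\bibitem{Pisztora} \'A. Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104, 1996.
\bibitem{Timar} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141, 2013.
\end{thebibliography}
\end{document}
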